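# Answer-Independent Parallel Repetition for Simply Connected Question Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

For two-prover games, the standard bounds on the value of the $n$-fold repetition deteriorate as the number of possible answers grows. Bounds that depend only on the distribution of the questions are far less developed. Outside special families of question graphs they come from the density Hales–Jewett theorem and decay more slowly than any iterated logarithm. We prove the bound $\exp(1-cn^{1/3})$, uniformly over answer sets and predicates, whenever the question graph becomes simply connected once its four-cycles are filled in. This condition holds for almost all bipartite graphs. The proof glues local laws into Markov chains indexed by walks, and shows that the joint law of the two ends of a chain barely changes when the walk is deformed. For an arbitrary question graph, it shows that a large repeated value forces perfect strategies on finite pieces of the universal cover. We do not reach a fully exponential rate.

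## 1. Introduction

Two-prover games are a basic model in the study of interactive proofs and hardness of approximation (Ben-Or et al., 1988; Raz, 1998). Let $Q=(X,Y,E)$ be a finite connected bipartite graph, called the *question graph*, and let $\mu$ be a probability distribution with support $E\subset X\times Y$. In a game $G$, a verifier draws $(a,b)$ from $\mu$, sends $a$ to one prover and $b$ to the other, and applies a predicate to the questions and the two answers. The value $\mathrm{val}(G)$ is the largest probability of acceptance that the provers can achieve without communicating. In the repeated game $G^n$ they receive $n$ independent pairs of questions at once and must win in every coordinate. We study

$$
\omega_\mu(n)=\sup\{\mathrm{val}(G^n): G \text{ has question distribution } \mu,\ \mathrm{val}(G)<1\}, \tag{1}
$$

where the answer sets are unrestricted.

The theorem of Raz (1998), as sharpened by Holenstein (2009), gives $\mathrm{val}(G^n)\le\exp(-c\gamma^3n/s)$ when $\mathrm{val}(G)=1-\gamma$ and the answers have $s$ bits. It says nothing about (1), because $s$ may exceed $n$. The dependence on $s$ disappears for projection predicates (Rao, 2011) and, with polynomial decay, for the specially structured games of Feige & Kilian (2000).

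Bounds on (1) are known as *forbidden subgraph bounds*. Feige & Verbitsky (2002) showed that they are equivalent to a problem in extremal graph theory, and Mittal (2025) gives a recent account of such equivalences. How fast (1) decays, and in particular when the decay is exponential, was asked by Feige & Verbitsky (2002) and again by Hązła et al. (2016). Exponential decay is known for complete bipartite graphs (Cai et al., 1992). It is also known for the graphs that Hązła et al. (2016) call constructible by conditioning, which include all graphs of treewidth two.

For other graphs, the only published bound of which we are aware is that of Verbitsky (1996), who applies the density Hales–Jewett theorem over an alphabet of size $|E|$. The resulting rates, whether taken from Polymath (2012) or from the primitive recursive bound of Shelah (2026), are slower than any iterated logarithm.

Our contribution is a stretched exponential bound under a topological condition that a typical question graph satisfies. If every closed walk in $Q$ can be contracted across four-cycles, then $O\{\log^3(1/\delta)\}$ repetitions reduce the value to $\delta\le1/2$, however long the answers are.

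Our development draws on several established tools:

* the decomposition of $\mu$ into product laws, and the relative entropy estimate for a typical coordinate (Raz, 1998; Holenstein, 2009);
* the embedding of one side of a bipartite graph by sampling from neighbourhoods, as in dependent random choice (Fox & Sudakov, 2011);
* the $L^q$ sampling argument of Croot & Sisask (2010);
* the conditionally independent gluing of laws with matching marginals (Vorob'ev, 1962).

The new step is to show that the glued laws are nearly invariant under homotopy. This allows the cycles of $Q$ to be closed with no reference to the answers. Covering spaces play a related role in agreement testing (Bafna & Minzer, 2024; Dikstein & Dinur, 2024).

## 2. Method

### 2.1. Simple connectivity and the main results

A *backtrack* is a subwalk of the form $(p,r,p)$. A *flip* replaces a subwalk $(p,r,p')$ by another subwalk $(p,r',p')$. Two walks are *homotopic* if they are related by flips and by inserting or deleting backtracks. This is the usual homotopy of paths in the complex obtained by attaching a disc to every four-cycle (see Matsushita, 2017; Wrochna, 2017).

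**Definition 1.** Let $P=(U,V,E_P)$ be a finite connected bipartite graph with at least one edge. A homomorphism $F:P\to Q$, with $F(U)\subset X$ and $F(V)\subset Y$, is *contractible* if any two walks in $P$ with the same endpoints have homotopic images. The graph $Q$ is *simply connected* if its identity map is contractible.

**Theorem 1.** *If $Q$ is simply connected, then there is a constant $c>0$, depending only on $\mu$, such that*

$$
\omega_\mu(n)\le \exp(1-cn^{1/3})\qquad (n\ge1).
$$

Theorem 1 follows from an embedding theorem for dense subsets of $E^n$, which we regard as subsets of $X^n\times Y^n$. All proofs are in the Supplementary Material.

**Theorem 2.** *Let $F:P\to Q$ be contractible. There is a constant $c>0$, depending only on $F$ and $\mu$, with the following property. If $S\subset E^n$ satisfies $\mu^n(S)\ge e^{-K}$, where $1\le K\le cn^{1/3}$, then there are a coordinate $i$ and strings $x^u\in X^n$ $(u\in U)$ and $y^v\in Y^n$ $(v\in V)$ such that*

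*(a) $(x^u,y^v)\in S$ for every $(u,v)\in E_P$;*

*(b) $x^u_i=F(u)$ and $y^v_i=F(v)$ for all $u$ and $v$;*

*(c) $(x^u_j,y^v_j)\in E$ for all $u$, all $v$ and all $j\ne i$.*

When $F$ is the identity and $S$ is the winning set of a strategy for $G^n$, properties (a) and (b) yield a perfect strategy for $G$. The rest of this section describes how the strings are found.

### 2.2. Local laws on the edges

Fix $S$ and a sample size $M$, which will be of order $K$. Write $x\sim y$ if $(x,y)\in S$. For a tuple $z$ of strings in $Y^n$, write $x\sim z$ if $x\sim y$ for every member $y$ of $z$. The symbol $\|\cdot\|$ denotes the $\ell^1$ norm of a measure, and $\delta_p$ is the unit mass at $p$.

A *cell* is a pair $(\alpha,\beta)$ of distributions on $X$ and $Y$ such that $\alpha\otimes\beta$ is supported on $E$. Put $R=2\lceil M^{1/2}\rceil$. We use two families of cells.

(A) For $a\in X$ and distinct neighbours $b,b'$ of $a$, take the cells $(\delta_a,\beta^{(t)})$, $t=0,\ldots,R$, where

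$$
\beta^{(t)}=\cos^2\{\pi t/(2R)\}\,\delta_b+\sin^2\{\pi t/(2R)\}\,\delta_{b'}.
$$

(B) For $a,a'\in X$ with common neighbours $b,b'$, take the cell $\{(\delta_a+\delta_{a'})/2,(\delta_b+\delta_{b'})/2\}$. Here $a=a'$ and $b=b'$ are allowed.

Fix a coordinate $i$ and a choice $\eta=(\alpha_j,\beta_j)_{j\ne i}$ of cells for the other coordinates. Let $X_a=\{x\in X^n:x_i=a\}$ and $Y_b=\{y\in Y^n:y_i=b\}$. The weights

$$
\alpha_\eta(x)=\prod_{j\ne i}\alpha_j(x_j),\qquad \beta_\eta(y)=\prod_{j\ne i}\beta_j(y_j)
$$

define probability distributions on each $X_a$ and on each $Y_b$, respectively. Set $d_b(x)=\beta_\eta\{y\in Y_b:x\sim y\}$.

A *state* at $a\in X$ is a single string $x\in X_a$, whereas a state at $b\in Y$ is a sample $z\in Y_b^M$. To each edge $(a,b)$ we attach the measure

$$
m_{ab}(x,z)=m_{ba}(z,x)=\alpha_\eta(x)\,\beta_\eta^M(z)\,1(x\sim z). \tag{2}
$$

Let $\rho_{b,x}$ be the law $\beta_\eta$ on $Y_b$ conditioned on $x\sim y$, and put $T_{ab}(x,\cdot)=\rho_{b,x}^M$. Let $T_{ba}(z,\cdot)$ be the law $\alpha_\eta$ on $X_a$ conditioned on $x\sim z$. If a conditioning event is null, we omit the conditioning. Thus $T_{ab}$ and $T_{ba}$ are Markov kernels, and they are the two conditional laws of (2).

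### 2.3. Gluing along walks

For a walk $w=(w_0,\ldots,w_k)$ with $k\ge1$, define a measure on sequences of states by

$$
\pi_w(s_0,\ldots,s_k)=m_{w_0w_1}(s_0,s_1)\prod_{j=1}^{k-1}T_{w_jw_{j+1}}(s_j,s_{j+1}). \tag{3}
$$

Let $\Gamma_w$ be the marginal of $(s_0,s_k)$. We control the effect on $\Gamma_w$ of two kinds of flip, which we call *moves*:

$$
(b,a,b')\leftrightarrow(b,a',b'),\qquad (a,b,a)\leftrightarrow(a,b',a). \tag{4}
$$

Here $a,a'\in X$ and $b,b'\in Y$, and $b=b'$ is allowed. Moves preserve length, but they generate homotopy once the walks have been padded.

**Lemma 1.** *Let $w$ and $w'$ be homotopic. For all sufficiently large $k$, any two walks of length $k$ obtained from $w$ and $w'$ by inserting backtracks are related by a sequence of moves.*

The next result is the main estimate. It holds for every question graph.

**Lemma 2.** *There is a constant $C_1$, depending only on $\mu$, with the following property. Suppose that $\mu^n(S)\ge e^{-K}$ and $C_1M(K/n)^{1/2}\le\epsilon$. Then $i$ and $\eta$ can be chosen so that $Z_*=\max_{(a,b)\in E}\|m_{ab}\|$ is at least $e^{-KM}/2$, and*

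$$
\|\Gamma_w-\Gamma_{w'}\|\le\epsilon Z_*
$$

*for every pair $w,w'$ of walks of length two displayed in (4).*

From now on we use this choice of $i$ and $\eta$, and we divide $m_{ab}$, $\pi_w$ and $\Gamma_w$ by $Z_*$.

**Lemma 3.** *Let $w$ be a walk of length $k\ge1$. Then*

*(a) $1-|E|\epsilon\le\|\pi_w\|\le1$;*

*(b) for every subwalk $w'$ of positive length, the corresponding marginal of $\pi_w$ is within $k\epsilon$ of $\pi_{w'}$;*

*(c) if $w'$ is obtained from $w$ by one move, then $\|\Gamma_w-\Gamma_{w'}\|\le(2k+1)\epsilon$.*

### 2.4. Closing the cycles

A chain run around a cycle does not in general return to its initial state. We only need it to reach a string whose neighbourhood gives nearly the same averages for a prescribed family of tests. For a walk that keeps passing through one vertex $b$, this holds because consecutive strings share a large sample.

**Lemma 4.** *Let $b\in Y$, let $(\mathcal T,\theta)$ be a finite probability space, and let $g:Y_b\times\mathcal T\to[0,1]$. Put $f_x(\tau)=\sum_y\rho_{b,x}(y)g(y,\tau)$. Suppose that $w$ has length $k\ge2$, has both endpoints in $X$, and visits no vertex of $Y$ other than $b$. Then, for every even integer $q\ge2$,*

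$$
\sum_{x,x'}\Gamma_w(x,x')\,\|f_x-f_{x'}\|_{L^q(\theta)}\le k\{(q/M)^{1/2}+k\epsilon\}.
$$

Lemmas 1 and 3 transfer this bound to homotopic walks. To prove Theorem 2, we run (3) along a tour of $P$ and draw each $y^v$ from the neighbourhood of one adjacent state. The test attached to $u$ asks whether the strings assigned to its neighbours have a common neighbour in $S$.

The arguments of these tests are drawn from laws with density $e^{O(K)}$, so $q$ and $M$ must be of order $K$. Lemma 2 then requires $n$ to be at least a constant multiple of $K^3$, which explains the exponent $1/3$.

## 3. Question graphs covered by the bound

A local condition suffices for simple connectivity.

**Proposition 1.** *If a bipartite graph $(X,Y,E)$ has no isolated vertices, and every set of at most three vertices of $X$ has a common neighbour, then the graph is connected and simply connected.*

**Corollary 1.** *Let $|X|=|Y|=N$, and include each edge independently with probability $p$, where $Np^3\ge4\log N$. With probability tending to one as $N\to\infty$, Theorem 1 applies to every distribution whose support is the resulting edge set. In particular, it applies to almost all bipartite graphs on $X\cup Y$.*

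Proposition 1 also covers the incidence graph of points and planes in a finite affine space, which is the question graph of the plane-versus-point test. Sparse examples include hypercubes, grids and quadrangulations of the sphere, whose square faces form simply connected complexes.

A further example is the cycle with shortcuts on $\mathbb Z/12\mathbb Z$, with steps $\pm1$ and $\pm3$. Hązła et al. (2016, §8) use it to show that not every graph is constructible by conditioning. A step of size three is homotopic to three unit steps, so every closed walk is homotopic to a power of the twelve-cycle. The twelve-cycle is in turn homotopic to the four-cycle $(0,3,6,9,0)$. The graph is therefore simply connected.

Table 1 compares the available bounds.

*Table 1. Bounds for two-prover games with arbitrary predicates.*

| Source | Question graphs | Depends on answer length $s$ | Decay |
|---|---|---|---|
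| Raz (1998) | All | Yes | $\exp(-cn/s)$ |
| Verbitsky (1996) | All | No | Density Hales–Jewett rate |
| Hązła et al. (2016) | Constructible | No | $\exp(-cn)$ |
| Theorem 1 | Simply connected | No | $\exp(-cn^{1/3})$ |

## 4. Extensions

### 4.1. Arbitrary question graphs

A homomorphism $F:P\to Q$ pulls a game $G$ back to a game $G_F$ on $P$, in which the edge $(u,v)$ carries the predicate of $\{F(u),F(v)\}$.

**Corollary 2.** *Let $F:P\to Q$ be contractible, and let $c$ be as in Theorem 2. If $\mathrm{val}(G^n)>\exp(1-cn^{1/3})$ for some $n$, then $G_F$ has a perfect strategy.*

One may take $P$ to be any finite connected subgraph of the universal cover of the complex in §2.1, with $F$ the covering map. Hence a game whose repeated value decays slowly has no inconsistency on that piece of the cover.

### 4.2. The role of contractibility

Theorem 2 is false without a topological hypothesis, even for sets of constant density. For a function $\phi$ on $E$, the *alternating sum* along a closed walk adds $\phi(a,b)$ for each step from $a$ to $b$ and subtracts it for each step from $b$ to $a$.

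**Proposition 2.** *Let $F:P\to Q$ be a homomorphism. Suppose that $\phi:E\to\mathbb Z/m\mathbb Z$ has alternating sum zero on every four-cycle, but not on the image of some closed walk of $P$. Then for every $n$ there is a set $S$ with $\mu^n(S)\ge1/m$ for which no strings satisfy (a)–(c) of Theorem 2.*

## 5. Discussion

For almost all question graphs, Theorem 1 replaces the density Hales–Jewett rate by a stretched exponential one. It falls short of the exponential decay asked about by Feige & Verbitsky (2002). Our argument uses samples whose size is proportional to $\log\{1/\mu^n(S)\}$, and an exponential bound along the same lines would seem to require samples of bounded size.

We also obtain no bound on (1) when $Q$ is not simply connected. Proposition 2 indicates that, in general, such graphs require copies that wind around $Q$ in several coordinates at once. Finally, an analogue for three or more provers would need a version of Lemma 4 for tests whose arguments overlap.

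---

# Supplementary Material

## S1. Proofs

**Proof of Lemma 1.** Call two walks *equivalent* if they are related by moves. A backtrack $(p,r,p)$ can be changed to $(p,r',p)$ by one move, on whichever side $p$ lies. In particular, $(p,r,p,r')$ is equivalent to $(p,r',p,r')$, which is the step $(p,r')$ followed by a backtrack at $r'$. Backtracks can therefore be redirected and slid along a walk, so all walks obtained from a given walk by inserting one backtrack are equivalent.

Inserting the same backtrack at the start of two equivalent walks gives equivalent walks. Hence insertion defines a map $\sigma$ on equivalence classes. It suffices to prove that homotopic walks satisfy $\sigma^r[w]=\sigma^{r'}[w']$ for some $r,r'\ge0$.

This is an equivalence relation on walks. It holds for the insertion of a backtrack, and for a flip whose middle vertex is in $X$, since that flip is a move. For a flip from $(a,b,a')$ to $(a,b',a')$, insert a backtrack to obtain $(a,b',a,b,a')$. One move turns this into $(a,b',a',b,a')$, which is $(a,b',a')$ followed by a backtrack. ∎

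**Proof of Lemma 2.** In this proof the measures are not divided by $Z_*$, constants depend only on $\mu$, and $0/0=0$.

*Step 1: a random choice of cells.* Let $\mu_0=\min_{e\in E}\mu(e)$. Spread mass $\mu_0/2$ uniformly over the cells of type (A), if there are any, and mass $\mu_0/2$ uniformly over those of type (B). The resulting mixture of the laws $\alpha\otimes\beta$ is pointwise at most $\mu$. Assign the remainder of $\mu$ to the cells $(\delta_a,\delta_b)$.

This gives a distribution $\lambda$ on cells under which $\alpha\otimes\beta$ has mean $\mu$. For some $c_0>0$, each cell of type (A) has probability at least $c_0/R$, and each cell of type (B) has probability at least $c_0$.

Draw $\omega=(\alpha_j,\beta_j)_{j\le n}$ from $\lambda^n$. Let $\alpha_\omega$ and $\beta_\omega$ be the corresponding product laws on $X^n$ and $Y^n$, and define

$$
d_\omega(x)=\beta_\omega\{y:x\sim y\},\qquad h_\omega(z)=\alpha_\omega\{x:x\sim z\},\qquad Z(\omega)=\sum_x\alpha_\omega(x)d_\omega(x)^M.
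$$

By Jensen's inequality, $\bar Z=\mathbb E\,Z(\omega)\ge\mu^n(S)^M\ge e^{-KM}$.

*Step 2: two relative entropy estimates.* Let $p$ and $r$ be laws of a triple $(\omega,A,B)$. Suppose that under $r$, given $\omega$, the variables $A,B_1,\ldots,B_n$ are independent, where $B=(B_1,\ldots,B_n)$. The chain rule and the superadditivity of relative entropy with respect to a product law give

$$
D(p\,\|\,r)\ge\sum_{i=1}^n\mathbb E_p\,D\{p(B_i\mid\omega,A)\,\|\,r(B_i\mid\omega)\}.
$$

By Pinsker's inequality and concavity,

$$
\frac1n\sum_{i=1}^n\|p(\omega,A,B_i)-p(\omega,A)\,r(B_i\mid\omega)\|\le\{2D(p\,\|\,r)/n\}^{1/2}. \tag{S1}
$$

For $z\in(Y^n)^M$ and $\zeta\in(Y^n)^{2M}$, consider the measures

$$
\nu_\omega(x,z,x')=\frac{\alpha_\omega(x)\alpha_\omega(x')\beta_\omega^M(z)\,1(x\sim z,\ x'\sim z)}{h_\omega(z)},
\qquad
\nu'_\omega(x,\zeta)=\frac{\alpha_\omega(x)\beta_\omega^{2M}(\zeta)\,1(x\sim\zeta)}{d_\omega(x)^M}.
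$$

Both have mass $Z(\omega)$, so $p=\lambda^n(\omega)\nu_\omega/\bar Z$ and $p'=\lambda^n(\omega)\nu'_\omega/\bar Z$ are probability laws. As reference laws $r$ and $r'$, draw $\omega$ from $\lambda^n$ and then draw all strings independently from $\alpha_\omega$ or $\beta_\omega$.

On their supports, $p/r=1/\{\bar Zh_\omega(z)\}$ and $p'/r'=1/\{\bar Zd_\omega(x)^M\}$. Moreover, $\mathbb E_p\{1/h_\omega(z)\}\le1/\bar Z$ and $\mathbb E_{p'}\{d_\omega(x)^{-M}\}\le1/\bar Z$. By Jensen's inequality, both relative entropies are at most $2\log(1/\bar Z)\le2KM$.

Write $z_i\in Y^M$ for the column formed by the $i$th coordinates of the members of $z$. Using the same symbol for a measure and its marginals, put

$$
e_i(\omega)=\sum_{x,x',\kappa}\bigl|\nu_\omega(x,x',z_i=\kappa)-\beta_i^M(\kappa)\nu_\omega(x,x')\bigr|,
$$

$$
e_i'(\omega)=\sum_{\zeta,a}\bigl|\nu'_\omega(\zeta,x_i=a)-\alpha_i(a)\nu'_\omega(\zeta)\bigr|.
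$$

Apply (S1) first with $A=(x,x')$ and $B_i=z_i$, and then with $A=\zeta$ and $B_i=x_i$. For a uniformly random $i$ we obtain

$$
\mathbb E\,e_i(\omega)\le2\bar Z(KM/n)^{1/2},\qquad \mathbb E\,e'_i(\omega)\le2\bar Z(KM/n)^{1/2}. \tag{S2}
$$

Now write $\omega=(\eta,o)$, where $o$ is the cell at coordinate $i$. For fixed $(i,\eta)$, let $\Sigma$ be the sum of $e_i(\eta,o)$ over the cells of type (A). Let $\Sigma'$ be the sum of $e_i'(\eta,o)$ over the cells of type (B).

*Step 3: the move $(a,b,a)\leftrightarrow(a,b',a)$.* We may assume that $b\ne b'$. Take $o=(\delta_a,\beta)$ with $\beta$ supported on $\{b,b'\}$. The function $h_\omega$ does not depend on $\beta$. Therefore, for $\kappa\in\{b,b'\}^M$,

$$
\nu_\omega(x,x',z_i=\kappa)=\beta^M(\kappa)\Lambda_\kappa(x,x'),
$$

where the measure $\Lambda_\kappa$ does not depend on $\beta$. Put $\Lambda_\beta=\sum_\kappa\beta^M(\kappa)\Lambda_\kappa$. Then

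$$
e_i(\eta,o)=\sum_\kappa\beta^M(\kappa)\|\Lambda_\kappa-\Lambda_\beta\|.
$$

Let $\beta=\beta^{(t)}$ and $\tilde\beta=\beta^{(t+1)}$, with corresponding cells $o$ and $\tilde o$. Since $R^2\ge4M$, the Hellinger affinity of $\beta^M$ and $\tilde\beta^M$ is

$$
\cos^M\{\pi/(2R)\}\ge1-\pi^2M/(8R^2)\ge1-\pi^2/32.
$$

By the Cauchy–Schwarz inequality, $\sum_\kappa\min\{\beta^M(\kappa),\tilde\beta^M(\kappa)\}$ is at least half the square of this affinity, and so exceeds $1/5$. Multiply the inequality

$$
\|\Lambda_\beta-\Lambda_{\tilde\beta}\|\le\|\Lambda_\kappa-\Lambda_\beta\|+\|\Lambda_\kappa-\Lambda_{\tilde\beta}\|
$$

by this minimum and sum over $\kappa$. This gives $\|\Lambda_\beta-\Lambda_{\tilde\beta}\|\le5\{e_i(\eta,o)+e_i(\eta,\tilde o)\}$. Summing over consecutive values of $t$,

$$
\|\Lambda_{\beta^{(t)}}-\Lambda_{\beta^{(t')}}\|\le10\Sigma\qquad(0\le t,t'\le R). \tag{S3}
$$

The measures at $t=0$ and $t=R$ are $\Gamma_{(a,b,a)}$ and $\Gamma_{(a,b',a)}$. Hence this move has error at most $10\Sigma$.

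*Step 4: the move $(b,a,b')\leftrightarrow(b,a',b')$.* We may assume that $a\ne a'$. Let $o=(\alpha,\beta)$ be the corresponding cell of type (B), and set

$$
H(x)=d_b(x)^M,\qquad H'(x)=d_{b'}(x)^M,\qquad J(x)=\bigl[\{d_b(x)+d_{b'}(x)\}/2\bigr]^M.
$$

Define

$$
\Psi_a(\zeta)=\beta_\eta^{2M}(\zeta)\sum_{x\in X_a}\alpha_\eta(x)\,1(x\sim\zeta)/J(x),
$$

and define $\Psi_{a'}$ in the same way. Then $\nu'_\omega(\zeta,x_i=a)=\tfrac12\beta^{2M}(\zeta_i)\Psi_a(\zeta)$, so that

$$
e_i'(\eta,o)=\tfrac12\sum_\zeta\beta^{2M}(\zeta_i)\,|\Psi_a(\zeta)-\Psi_{a'}(\zeta)|. \tag{S4}
$$

Let $\tilde\Gamma_a$ be the restriction of $\Psi_a$ to $Y_b^M\times Y_{b'}^M$. If $b=b'$, then $\tilde\Gamma_a=\Gamma_{(b,a,b)}$, and (S4) bounds the error of the move by $2\Sigma'$.

Suppose that $b\ne b'$. The functions $\Psi_a$ and $\Psi_{a'}$ are invariant under permutations of the $2M$ members of $\zeta$. In (S4), retain only those $\zeta$ whose column $\zeta_i$ contains $b$ exactly $M$ times. Since $\binom{2M}{M}4^{-M}\ge1/(2M^{1/2})$, we obtain

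$$
\|\tilde\Gamma_a-\tilde\Gamma_{a'}\|\le4M^{1/2}\Sigma'.
$$

Both $\Gamma_{(b,a,b')}$ and $\tilde\Gamma_a$ are mixtures of the laws $\rho_{b,x}^M\otimes\rho_{b',x}^M$ over $x\in X_a$. Their weights are $\alpha_\eta H$ and $\alpha_\eta HH'/J$, respectively. We claim that

$$
|HH'/J-H|\le2|H-J|+2|H'-J|.
$$

If $H\le2J$, the left side is at most $2|H'-J|$. If $H>2J$, then the inequality $HH'\le J^2$ shows that the left side is at most $H\le2(H-J)$.

The measures $\alpha_\eta H$, $\alpha_\eta J$ and $\alpha_\eta H'$ on $X_a$ are the first marginals of $\Lambda_{\beta^{(t)}}$ at $t=0$, $R/2$ and $R$. By (S3), $\|\Gamma_{(b,a,b')}-\tilde\Gamma_a\|\le40\Sigma$, and the same bound holds for $a'$. Consequently, every move in (4) has error at most

$$
\Delta(i,\eta)=80\Sigma+4M^{1/2}\Sigma'.
$$

*Step 5: the choice of $i$ and $\eta$.* The lower bounds on $\lambda$ give $\mathbb E\,\Sigma\le(R/c_0)\,\mathbb E\,e_i(\omega)$ and $\mathbb E\,\Sigma'\le c_0^{-1}\mathbb E\,e'_i(\omega)$. By (S2) and $R\le4M^{1/2}$, there is a constant $C_1$ such that

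$$
\mathbb E\,\Delta\le\tfrac12C_1\bar ZM(K/n)^{1/2}\le\epsilon\bar Z/2.
$$

For every cell $o=(\alpha,\beta)$, convexity gives $Z(\eta,o)\le\sum_{a,b}\alpha(a)\beta(b)\|m_{ab}\|\le Z_*$. Thus

$$
\mathbb E\,(\Delta/\epsilon+e^{-KM}/2)\le\bar Z\le\mathbb E\,Z_*.
$$

Some pair $(i,\eta)$ therefore satisfies $\Delta/\epsilon+e^{-KM}/2\le Z_*$, which gives both assertions. ∎

**Proof of Lemma 3.** Take first marginals in Lemma 2 for the moves $(a,b,a)\leftrightarrow(a,b',a)$ and $(b,a,b)\leftrightarrow(b,a',b)$. This shows that

$$
\text{the marginals at a common vertex of the measures on two edges differ by at most }\epsilon. \tag{S5}
$$

Every edge measure has mass at most one, and at least one has mass exactly one. Since $Q$ is connected and the kernels in (3) preserve mass, (a) follows.

Markov kernels do not increase the $\ell^1$ norm. Induction using (S5) therefore shows that the marginal of $(s_j,s_{j+1})$ under $\pi_w$ is within $j\epsilon$ of $m_{w_jw_{j+1}}$. Applying the subsequent kernels proves (b).

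For (c), suppose that the move changes $w_j$. By (b) and Lemma 2, the marginals of $(s_{j-1},s_{j+1})$ under $\pi_w$ and $\pi_{w'}$ differ by at most $(2k+1)\epsilon$. By the Markov property, $\Gamma_w$ is obtained from this marginal by drawing $s_0$ given $s_{j-1}$ and, independently, $s_k$ given $s_{j+1}$. These two kernels can be taken to be the same for $w$ and $w'$, because the walks agree up to position $j-1$ and from position $j+1$ onwards. This proves (c). ∎

**Proof of Lemma 4.** For $z\in Y_b^M$, let $f_z(\tau)$ be the average of $g(y,\tau)$ over the members $y$ of $z$. Under $m_{ab}$, given $x$, these members are independent with law $\rho_{b,x}$. For each $\tau$, Hoeffding's inequality bounds the conditional probability of $|f_z(\tau)-f_x(\tau)|>t$ by $2\exp(-2Mt^2)$. Integrating this bound gives

$$
\mathbb E\{|f_z(\tau)-f_x(\tau)|^q\mid x\}\le2\,(q/2)!\,(2M)^{-q/2}\le(q/M)^{q/2}.
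$$

Average over $\tau$, apply Jensen's inequality and use $\|m_{ab}\|\le1$. We obtain

$$
\sum_{x,z}m_{ab}(x,z)\,\|f_z-f_x\|_{L^q(\theta)}\le(q/M)^{1/2}.
$$

The norm in this sum never exceeds one. By Lemma 3(b), the integral of $\|f_{s_j}-f_{s_{j+1}}\|_{L^q(\theta)}$ against $\pi_w$ is therefore at most $(q/M)^{1/2}+k\epsilon$. Summing over the $k$ steps completes the proof. ∎

**Proof of Theorem 2.**

*Step 1: the tour.* Take a walk in $P$ that visits every vertex of $U$, and mark one visit to each. Insert $r\ge1$ backtracks immediately after each mark. Let $W$ be the image of the resulting walk under $F$, and let $k$ be its length.

Suppose that distinct $u,u'\in U$ have a common neighbour $v$, and that $u$ is marked first. Since $F$ is contractible, the part of $W$ between their marks is homotopic to $(F(u),F(v),F(u'))$. This part contains at least $r$ inserted backtracks. By Lemma 1, if $r$ is large enough, it is related by moves to the walk

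$$
\bigl(F(u),F(v),F(u'),F(v),F(u'),\ldots,F(v),F(u')\bigr) \tag{S6}
$$

of the same length. Fix one value of $r$ that works for all such triples. The length $k$ and the numbers of moves then depend only on $F$. Below, $C$ denotes constants that depend only on $F$.

*Step 2: the random strings.* Let $\epsilon\in(0,1)$ be a constant to be chosen, and put

$$
q=2|V|\lceil K\rceil,\qquad M=\lceil q/\epsilon^2\rceil.
$$

Since $M=O(K/\epsilon^2)$, the hypothesis of Lemma 2 holds for $K\le cn^{1/3}$, provided that $c$ is small enough in terms of $\epsilon$, $F$ and $\mu$. Fix $i$ and $\eta$ as in that lemma.

Under $\pi_W$, let $\xi^u\in X_{F(u)}$ be the state at the mark of $u$. For each $v\in V$, fix a neighbour $u(v)$. Given the states, draw the strings $y^v$ independently, with $y^v$ having law $\rho_{F(v),\xi^{u(v)}}$.

Let $\mathcal B$ be the event that $d_{F(v)}(\xi^u)<e^{-K}/2$ for some $(u,v)\in E_P$. For any edge $(a,b)$ of $Q$,

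$$
m_{ab}\{d_b(x)<e^{-K}/2\}\le(e^{-K}/2)^M/Z_*\le2^{1-M}\le\epsilon.
$$

By Lemma 3(b) and (S5), the marginal of $\xi^u$ is within $(k+1)\epsilon$ of the first marginal of $m_{F(u)F(v)}$. Hence $\pi_W(\mathcal B)\le C\epsilon$.

*Step 3: the test at a vertex.* Fix $u\in U$, with neighbours $v_1,\ldots,v_d$. Let $g_u$ be the function on $\prod_jY_{F(v_j)}$ that equals one if some $x\in X_{F(u)}$ with $\alpha_\eta(x)>0$ satisfies $x\sim y$ for every argument $y$, and equals zero otherwise.

Fix the states outside $\mathcal B$. If the $j$th argument is drawn from $\rho_{F(v_j),\xi^u}$, independently for each $j$, then $g_u=1$ almost surely, with witness $x=\xi^u$. We replace these laws one at a time by $\rho_{F(v_j),\xi^{u(v_j)}}$.

For the $j$th replacement, let $\tau$ denote the other $d-1$ arguments, and let $\theta$ be the product of the laws $\beta_\eta$ on their domains. Define $f_x$ as in Lemma 4, with $b=F(v_j)$ and $g=g_u$. Neither $\theta$ nor the map $x\mapsto f_x$ depends on the states.

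Outside $\mathcal B$, the current law of $\tau$ has density at most $(2e^K)^{|V|}\le e^q$ with respect to $\theta$. By Hölder's inequality, the replacement changes the conditional mean of $g_u$ by at most

$$
e\,\|f_{\xi^u}-f_{\xi^{u(v_j)}}\|_{L^q(\theta)}. \tag{S7}
$$

If $u(v_j)=u$, this quantity is zero. Otherwise, Step 1 and Lemma 3(b) and (c) show that the joint marginal of the two states, taken in the order of their marks, is within $C\epsilon$ of $\Gamma_w$. Here $w$ is a walk of the form (S6) through $F(v_j)$. The quantity (S7) is symmetric in the two states and bounded by $e$. By Lemma 4, its integral against $\pi_W$ is at most

$$
ek\{(q/M)^{1/2}+k\epsilon\}+C\epsilon\le C\epsilon.
$$

*Step 4: conclusion.* Sum over $j$ and $u$, and add the mass of $\mathcal B$. The event that $g_u(y^{v_1},\ldots,y^{v_d})=0$ for some $u$ has mass at most $C_2\epsilon$, where $C_2$ depends only on $F$. By Lemma 3(a), the total mass is at least $1-|E|\epsilon$.

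Choose $\epsilon=1/\{2(C_2+|E|)\}$. Then some outcome of positive mass passes every test. For this outcome, let $x^u$ be a witness for $g_u$. Properties (a) and (b) hold by construction. For $j\ne i$, every $x^u_j$ lies in the support of $\alpha_j$ and every $y^v_j$ lies in the support of $\beta_j$. Since $(\alpha_j,\beta_j)$ is a cell, (c) follows. ∎

**Proof of Corollary 2 and Theorem 1.** Suppose that $\mathrm{val}(G^n)>\exp(1-cn^{1/3})$. Then $K=cn^{1/3}$ exceeds one. By averaging, there is a deterministic strategy whose winning set $S$ has $\mu^n(S)\ge e^{-K}$. Let $i$, $x^u$ and $y^v$ be given by Theorem 2.

In $G_F$, let the first prover answer $u$ with the $i$th answer that this strategy gives to $x^u$. Let the second prover answer $v$ with the $i$th answer that it gives to $y^v$. For $(u,v)\in E_P$, the strategy wins every coordinate of $(x^u,y^v)$, and the questions in coordinate $i$ are $F(u)$ and $F(v)$. The new strategy is therefore perfect, which proves Corollary 2. Theorem 1 is the case in which $F$ is the identity. ∎

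**Proof of Proposition 1 and Corollary 1.** Connectivity is immediate. Consider a subwalk $(a,b,a',b',a'')$, and let $b''$ be a common neighbour of $a$, $a'$ and $a''$. Two flips turn the subwalk into $(a,b'',a',b'',a'')$, and deleting a backtrack leaves $(a,b'',a'')$.

Thus every walk between vertices of $X$ is homotopic to a walk of length two, and two such walks with the same endpoints differ by at most one flip. If an endpoint lies in $Y$, extend both walks by the same edge, apply the preceding case, then step back along that edge and delete the backtrack. This proves Proposition 1.

In the random graph, the probability that some set of at most three vertices of $X$ has no common neighbour is at most $N^3(1-p^3)^N\le1/N$. The probability that $Y$ has an isolated vertex is at most $N(1-p)^N\le N^{-3}$. Taking $p=1/2$ gives the last assertion of Corollary 1. ∎

**Proof of Proposition 2.** Let $S$ be a level set of $\Phi(x,y)=\sum_j\phi(x_j,y_j)$ of largest measure, so that $\mu^n(S)\ge1/m$. Suppose that strings satisfying (a)–(c) exist. By (a), the alternating sum of $\Phi(x^u,y^v)$ along the given closed walk of $P$ is zero.

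By (c), each coordinate $j\ne i$ traces a closed walk in a complete bipartite subgraph of $Q$. Fix an edge $(a_0,b_0)$ of that subgraph. On the subgraph, $\phi(a,b)=\phi(a,b_0)+\phi(a_0,b)-\phi(a_0,b_0)$, so coordinate $j$ contributes zero to the alternating sum. By (b) and the hypothesis, coordinate $i$ contributes a nonzero amount. This is a contradiction. ∎
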